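\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{defin}{Definition}
\newtheorem*{trm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Correction with almost lacunary spectrum]{Men$'$shov's correction theorem with almost lacunary spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a sequence $\rho_k$ tending to zero arbitrarily slowly, we construct integers $\lambda_k$ with $\lambda_{k+1}/\lambda_k\ge 1+\rho_k$ and the following property. Every measurable function on the circle agrees, off a set of arbitrarily small measure, with a function whose Fourier series converges uniformly and involves only the frequencies $\pm\lambda_k$. Neither the gap condition nor the order of the accompanying norm estimate can be improved. More generally, the spectrum can be placed in any set that contains enough perturbed arithmetic progressions. We also give a version for the real line and a version with the sharp logarithmic estimate.
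\end{abstract}
\maketitle

\section{Introduction}

The uncertainty principle forbids a nonzero function to vanish on a large set if its spectrum is too thin, and one would like to know exactly how thin is too thin. On the circle, the classical prohibition is Zygmund's theorem: a Hadamard lacunary Fourier series that vanishes on a set of positive measure is trivial \cite[Ch.~V]{Z}. At the other extreme are the correction theorems. They say that, on a set of almost full measure, a function with thin spectrum can do anything at all.

Recall Men$'$shov's theorem: after a change on a set of small measure, every measurable function has a uniformly convergent Fourier series. The spectrum of the new function can be placed in any symmetric set containing arbitrarily long intervals; see Arutyunyan \cite{A}, Kislyakov \cite{K85}, and Ivanishvili and Kislyakov \cite{IK}. On the line, Nazarov and Olevskii \cite{NO} found the indicator function of a set of finite measure whose spectrum lies in such a set, apart from a compact piece. Their construction was turned into a correction theorem in \cite{K19}. Kislyakov and Perstneva \cite{KP} added uniform boundedness of the Fourier sums, and deduced a correction theorem for bounded functions that combines a thin spectrum with the sharp logarithmic estimate of \cite{K79,K95}.

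To our knowledge, every correction theorem of this kind needs long intervals in the spectrum. The ratio, and even the difference, of neighboring frequencies is then as small as it can be, so these results stay far from Zygmund's theorem. Large gaps have been achieved for a different problem. Kozma and Olevskii \cite{KO} showed that every measurable function is the sum of an almost everywhere convergent trigonometric series whose frequencies are almost Hadamard lacunary, or are almost the squares. These series are in general not Fourier series. The harmonics of the given function are moved one at a time, and the size of the resulting polynomials is no longer controlled by the size of that function.

We prove that the correction theorem itself remains true up to Zygmund's borderline. \emph{For every sequence $\rho_k\to0$, Men$'$shov's theorem holds with a fixed spectrum $\{\pm\lambda_k\}$ satisfying $\lambda_{k+1}/\lambda_k\ge1+\rho_k$.} If a bounded function $f$ is changed on a set of measure $\eps$, the partial sums of the new function are $O(\|f\|_\infty/\eps)$, which is the best possible order even for spectra with long intervals. Our general condition on the spectrum covers the symmetric sets with long intervals, the almost squares, and some sets with no three consecutive elements, such as the Thue--Morse set.

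Here is the idea. The usual proofs multiply $f$ by a rapidly oscillating function $Q$ that has mean zero and equals $1$ on most of the circle. This produces many shifted copies of the spectrum of $f$, whence the long intervals. We let the phase of $Q$ depend on $x$, and consider $f(x)Q(z+\phi(x,y))$ with auxiliary variables $y,z$. The size of the product, and the measure of the set where it equals $f$, do not depend on $\phi$. It turns out that, for an \emph{arbitrary} function $f=\pm1$ on a finite field, $\phi$ can be chosen so that every frequency in $(y,z)$ comes with only \emph{one} frequency in $x$. The phase is a quadratic form in $y$, and $f$ appears as the sign of a Gauss sum. When the auxiliary variables are replaced by large multiples of $x$, the spectrum becomes a perturbed arithmetic progression with a difference as large as we like.

Section 2 contains the definitions, examples, and statements. The proofs are in Section 3.

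\section{Preliminaries and precise statements}

We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. The measure of a set $E$ is $|E|$, and its indicator function is $\chi_E$. The letter $C$ stands for absolute constants. Let $U$ be the completion of the trigonometric polynomials on $\T$ in the norm
\[
\|g\|_U=\sup_{a\le b}\Big\|\sum_{k=a}^b\widehat g(k)e(kx)\Big\|_\infty .
\]
Every $g\in U$ is continuous, and both its Fourier series and the conjugate series converge uniformly.

\begin{defin}[Ample sets]
A set $\Lambda\subset\Z$ is ample if for every finite sequence of integers $k_1,\dots,k_n$ there are arbitrarily large integers $N$ such that, for some integer $T\ge0$,
\begin{equation}\label{ample}
\pm(T+jN+k_j)\in\Lambda,\qquad j=1,\dots,n.
\end{equation}
It is strongly ample if this holds with $T=0$.
\end{defin}

\begin{example}\label{intervals}
A symmetric set containing arbitrarily long intervals is ample. So the union of the two members of a sufficient pair in $\Z$, in the sense of \cite{K85,KP}, is ample.
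\end{example}

The next three constructions are modeled on those in \cite{KO}. In each of them we list all finite sequences of integers, each infinitely many times, and devote one step to each entry $k_1,\dots,k_n$ of the list.

\begin{example}\label{hadamard}
\emph{If $\rho_k>0$ and $\rho_k\to0$, there are positive integers $\lambda_k$ with $\lambda_{k+1}/\lambda_k\ge1+\rho_k$ such that $\{\pm\lambda_k\}$ is strongly ample.}

Start with $\lambda_1=1$, and suppose that $\lambda_1,\dots,\lambda_r$ have been chosen. Take $r'\ge r$ such that $\rho_k<1/n$ for $k>r'$. Choose $\lambda_{r+1},\dots,\lambda_{r'}$ growing fast enough, and put $\lambda_{r'+j}=jN+k_j$ for $j=1,\dots,n$. As $N\to\infty$, the ratio $\lambda_{r'+j+1}/\lambda_{r'+j}$ tends to $1+1/j>1+1/n$. Thus any large $N$ will do. For later use we also arrange that all differences $\lambda_{k+1}-\lambda_k$ created at this step exceed $2\lambda_r$.
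\end{example}

\begin{example}\label{interlace}
\emph{If $\mu_1<\mu_2<\dots$ are positive integers and $\mu_{k+1}/\mu_k\to1$, there is a strongly ample set $\{\pm\lambda_k\}$ with $\mu_k\le\lambda_k<\mu_{k+1}$.} Indeed, for large $N$ the points $jN+k_j$ fall into distinct intervals $[\mu_k,\mu_{k+1})$ that have not been used yet. Take them as the corresponding $\lambda_k$, and put $\lambda_k=\mu_k$ for the indices that are never used.
\end{example}

\begin{example}\label{squares}
\emph{If $0\le W(k)\to\infty$, there is an ample set $\{\pm\lambda_k\}$ with $|\lambda_k-k^2|\le W(k)$.} Here we take $T=a^2$ and $N=2a$ with $a$ large, and put $\lambda_{a+j}=T+jN+k_j=(a+j)^2+k_j-j^2$. For the other indices, $\lambda_k=k^2$.
\end{example}

\begin{example}\label{morse}
Let $t(k)=\pm1$ according as the sum of the binary digits of $|k|$ is even or odd. \emph{The set $\{t=1\}$ is ample,} although it contains no three consecutive integers. By Konieczny's theorem \cite{Kon}, every Gowers norm of $t$ on $[1,X]$ tends to zero as $X\to\infty$. By the generalized von Neumann inequality \cite[\S7]{GT}, so does the mean of $\prod_{j\in J}t(T+jN+k_j)$ over $X\le T,N\le2X$, for each nonempty $J\subset\{1,\dots,n\}$. Hence the proportion of pairs $(T,N)$ satisfying \eqref{ample} tends to $2^{-n}$.
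\end{example}

Now we state the main result.

\begin{theorem}\label{main}
Let $\Lambda$ be ample. For every $f\in L^\infty(\T)$ and every $\eps\in(0,1)$ there is a function $g\in U$ such that
\begin{enumerate}
\item $|\{f\ne g\}|<\eps$;
\item the spectrum of $g$ lies in $\Lambda$;
\item $\|g\|_U\le C\eps^{-3}\|f\|_\infty$.
\end{enumerate}
If $\Lambda$ is strongly ample, then $\eps^{-3}$ can be replaced by $\eps^{-1}$.
\end{theorem}

Truncation shows that (1) and (2) can be achieved for every measurable $f\colon\T\to\mathbb{C}$. Together with Example \ref{hadamard}, this gives the statement announced in the Introduction.

\begin{corollary}\label{cor}
Let $\rho_k>0$ and $\rho_k\to0$. There are positive integers $\lambda_k$ with $\lambda_{k+1}/\lambda_k\ge1+\rho_k$ such that, for every $\eps\in(0,1)$, every measurable function $f$ on $\T$ coincides off a set of measure less than $\eps$ with the sum $g$ of a uniformly convergent series
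\[
\sum_{k\ge1}\big(a_ke(\lambda_kx)+b_ke(-\lambda_kx)\big).
\]
If $f$ is bounded, one can have $\|g\|_U\le C\eps^{-1}\|f\|_\infty$.
\end{corollary}

\begin{remark}
The corollary is sharp in both respects. If $\inf\rho_k>0$, Zygmund's theorem shows that $\chi_{[0,1/2]}$ cannot be corrected on a set of measure less than $1/2$, even when finitely many additional frequencies are allowed. Next, if $\widehat g(0)=0$ and $g=1$ off a set of measure $\eps$, then $\|g\|_\infty\ge(1-\eps)/\eps$. We do not claim that the exponent $3$ for general ample sets is optimal.
\end{remark}

For an integrable function $g$ on $\T$ or $\R$, let $S_Rg$ be its partial Fourier sum or integral over $[-R,R]$, and put $\|g\|_u=\sup_R\|S_Rg\|_\infty$. Let $U(\R)$ be the space of continuous $g\in L^1(\R)$ such that $S_Rg\to g$ uniformly. It is complete in the norm $\|g\|_u+\|g\|_1$. On the line, the growing intervals of \cite{NO,K19,KP} can be replaced by intervals of fixed length.

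\begin{theorem}\label{line}
Let $\Lambda\subset\Z$ be ample, let $f$ be a measurable function on $\R$ that vanishes outside a set of finite measure, and let $\eps>0$. Then there is $g\in U(\R)$ with spectrum in $\Lambda+[-1,1]$ such that $|\{f\ne g\}|<\eps$.
\end{theorem}

If an additional compact set of frequencies is allowed, we recover the logarithmic estimate, whose order is optimal on the circle with no restriction on the spectrum \cite{K79}. Put $\widetilde\Lambda=\Lambda$ for the circle and $\widetilde\Lambda=\Lambda+[-1,1]$ for the line.

\begin{theorem}\label{sharp}
Let $\Lambda$ be ample and $0<\eps<1$. Let $f$ be a measurable function on $\T$ or $\R$ that vanishes outside a set of finite measure, with $|f|\le1$. Then there is $g$ in $U$ or $U(\R)$, respectively, such that
\[
|\{f\ne g\}|<\eps,\qquad\|g\|_\infty\le1+\eps,\qquad\|g\|_u\le C\log(2+\eps^{-1}\|f\|_1),
\]
and the spectrum of $g$ lies in $K\cup\widetilde\Lambda$ for some compact set $K$.
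\end{theorem}

For sufficient pairs, with bounded rather than convergent partial sums and with $20$ in place of $1+\eps$, this is the final theorem of \cite{KP}.

\begin{remark}
In contrast, the main theorem of \cite{KP}, where the corrected function is again an indicator, does not extend to all ample sets. Let $\Lambda$ be the set of Example \ref{hadamard}, and suppose that $h=2\chi_E-1$ has spectrum in $K\cup\Lambda$ with $K$ finite. There are arbitrarily large $D$ such that the points of $\Lambda\setminus[-D,D]$ lie outside $[-3D,3D]$ and are more than $2D$ apart. For such $D$ with $K\subset[-D,D]$, write $h=h_0+h_1$, where $h_0=S_Dh$. Keeping only the frequencies in $[-2D,2D]$ in the identity $h^2=1$, we get $h_0^2+\|h_1\|_2^2=1$. So $h_0$ is constant. Letting $D\to\infty$, we see that $|E|$ is $0$ or $1$.
\end{remark}

\section{Proofs}

\subsection{Gauss sums}
Let $q$ be an odd prime. For $a\in\F_q$ we write $e_q(a)=e(a/q)$, and $(\frac aq)$ is the Legendre symbol. If $B$ is an invertible symmetric $n\times n$ matrix over $\F_q$, then diagonalization gives the classical formula
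\begin{equation}\label{gauss}
\sum_{b\in\F_q^n}e_q(b\cdot Bb)=\Big(\frac{\det B}q\Big)\tau^n,\qquad\text{where}\quad\tau=\sum_{a\in\F_q}e_q(a^2)\ne0 .
\end{equation}
The next lemma is the heart of the paper. It uses the familiar formula for the Fourier transform of a quadratic character (see Weil \cite{W}). The point is that the sign in \eqref{gauss} can be prescribed at will along a line in the space of matrices, and that it does not change when a matrix of even order is multiplied by a scalar.

\begin{lemma}\label{field}
Let $n=q+1$, and let $\sigma\colon\F_q\to\{\pm1\}$ be arbitrary. There is a function $\phi\colon\F_q\times\F_q^n\to\F_q$ such that for every nonzero $\nu\in\F_q$
\begin{equation}\label{wave}
\sigma(u)\,e_q\big(\nu\phi(u,y)\big)=\sum_{b\in\F_q^n}c_\nu(b)\,e_q\big(k_\nu(b)u+b\cdot y\big),\qquad u\in\F_q,\ y\in\F_q^n,
\end{equation}
with some $c_\nu(b)\in\mathbb{C}$ and $k_\nu(b)\in\F_q$.
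\end{lemma}

\begin{proof}
By Lagrange interpolation, there is a polynomial $P_0\in\F_q[t]$ of degree less than $q$ with $(\frac{P_0(u)}q)=\sigma(u)$ for all $u\in\F_q$. The polynomial $P=t(t^q-t)+P_0$ has the same values on $\F_q$ and is monic of degree $n$.

On the algebra $\F_q[t]/(P)$, with the basis $1,t,\dots,t^{n-1}$, let $\langle a,b\rangle$ be the coefficient of $t^{n-1}$ in $ab$. This bilinear form is symmetric. It is nondegenerate because $\langle a,t^{n-1-r}\rangle\ne0$ if $a$ has degree $r$. Let $J$ be its matrix, and let $A$ be the matrix of multiplication by $t$. The characteristic polynomial of $A$ is $P$, and $JA$ is symmetric because $\langle ta,b\rangle=\langle a,tb\rangle$. Therefore the matrices
\[
B_u=uJ-JA,\qquad u\in\F_q,
\]
are symmetric, and $\det B_u=P(u)\det J\ne0$. Put $\phi(u,y)=y\cdot B_u^{-1}y$.

We substitute $b\mapsto b+\nu B_u^{-1}y$ in the sum below, and then use \eqref{gauss} and the fact that $n$ is even:
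\begin{align*}
\sum_be_q\big(-\nu^{-1}b\cdot B_ub+2b\cdot y\big)&=e_q\big(\nu\phi(u,y)\big)\sum_be_q\big(-\nu^{-1}b\cdot B_ub\big)\\
&=\Big(\frac{\det J}q\Big)\tau^n\,\sigma(u)\,e_q\big(\nu\phi(u,y)\big).
\end{align*}
The general term on the left is a constant multiple of $e_q(-\nu^{-1}(b\cdot Jb)u+2b\cdot y)$. Taking $2b$ as the new summation index, we obtain \eqref{wave}.
\end{proof}

\subsection{Graph polynomials}
By a \emph{graph polynomial} on $\T\times\T^d$ we mean a finite sum
\[
\sum_{b\in\Z^d}c_b\,e(k_bx+b\cdot v),\qquad k_b\in\Z.
\]
In other words, a point of its spectrum is determined by its projection to $\Z^d$. We transfer Lemma \ref{field} to the torus. To avoid a loss in the uniform norm, we round $x$ to a grid whose position is one more variable.

\begin{lemma}\label{torus}
Let $\sigma\colon\T\to\{\pm1\}$ be measurable, $m\in\mathbb{N}$, and $\delta>0$. There exist $d$, a measurable function $\theta\colon\T\times\T^d\to\T$, and graph polynomials $\Psi_1,\dots,\Psi_m$ on $\T\times\T^d$ such that
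\[
|\Psi_\nu|\le1,\qquad\big\|\Psi_\nu-\sigma(x)e(\nu\theta(x,v))\big\|_1<\delta,\qquad\nu=1,\dots,m.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is a step function with finitely many jumps. We choose a large integer $M$ and then a large odd prime $q>\max(M,m)$. Let $n$ and $\phi$ be given by Lemma \ref{field} for the function $u\mapsto\sigma(u/q)$. For $x,s\in\T$ and $t\in\T^n$ put
\[
X(x,s)=x-\frac{\{Mx+s\}}M\in\T,\qquad u(x,s)=\lfloor qX(x,s)\rfloor\in\F_q,\qquad y(t)=(\lfloor qt_i\rfloor)_{i=1}^n\in\F_q^n,
\]
where $\{\cdot\}$ is the fractional part. With $v=(s,t)$ and $d=n+1$, define
\[
\theta(x,v)=\frac1q\,\phi\big(u(x,s),y(t)\big),\qquad F_\nu(x,v)=\sigma\Big(\frac{u(x,s)}q\Big)e(\nu\theta(x,v)).
\]
The point $u(x,s)/q$ is within $2/M$ of $x$. So $\|F_\nu-\sigma(x)e(\nu\theta)\|_1<\delta/3$ if $M$ is large, whatever $q>M$ is.

For fixed $s$, the function $X(\cdot,s)$ is constant on each of $M$ arcs that partition $\T$. Hence $\|F_\nu(\cdot+h,\cdot)-F_\nu\|_1\le2M|h|$. Let $F_\nu'$ be the Fej\'er mean of $F_\nu$ of degree $(q-1)/2$ in the variable $x$. The last bound does not involve $q$, so $\|F_\nu'-F_\nu\|_1<\delta/3$ if $q$ is large. Finally, let $\Psi_\nu$ be a Fej\'er mean of $F_\nu'$ in the variables $v$, of degree so large that $\|\Psi_\nu-F_\nu'\|_1<\delta/3$. Clearly, $|\Psi_\nu|\le1$.

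It remains to look at the spectrum. We have $u(x+1/q,s-M/q)=u(x,s)+1$. Therefore every point $(\kappa,l)$ in the spectrum of $e_q(ku(x,s))$ satisfies $\kappa-Ml\equiv k\pmod q$. In the same way, every point $\beta\in\Z^n$ in the spectrum of $e_q(b\cdot y(t))$ satisfies $\beta\equiv b\pmod q$. By \eqref{wave}, every point $(\kappa,l,\beta)$ in the spectrum of $F_\nu$ satisfies
\[
\kappa\equiv Ml+k_\nu(\beta\bmod q)\pmod q.
\]
In the spectrum of $\Psi_\nu$ we also have $|\kappa|<q/2$, so $\kappa$ is determined by $(l,\beta)$.
\end{proof}

The auxiliary variables will be removed with the help of a standard fact.

\begin{lemma}\label{subst}
Let $F(x,v)$ be a bounded measurable function on $\T\times\T^d$ that is continuous in $v$, uniformly with respect to $x$. Then the integral of $F(x,t,Rt,\dots,R^{d-1}t)$ over $\T^2$ tends to $\iint F$ as the integer $R$ tends to infinity. If $d=1$, then also $\int_\T F(x,Nx)\,dx\to\iint F$ as $N\to\infty$.

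In particular, let $H$ be continuous on $\T\times\T^d$, let $f\in L^\infty(\T)$, and suppose that $|H-f(x)|\le\delta$ off a set of measure less than $\eps$. After either substitution, with $R$ or $N$ large, we have $|H-f(x)|\le2\delta$ off a set of measure less than $\eps$.
\end{lemma}

\begin{proof}
Uniform approximation by Fej\'er means in $v$ reduces the first part to the case $F=a(x)e(b\cdot v)$. For $b\ne0$, the first integral vanishes for large $R$, and the second tends to zero by the Riemann--Lebesgue lemma. For the second part, take $F=\min(1,(|H-f|/\delta-1)_+)$.
\end{proof}

\subsection{Uniform boundedness of partial sums}
For a graph polynomial $H(x,t)=\sum_jc_je(k_jx+jt)$ on $\T^2$, put
\[
\|H\|_*=\sup_{a\le b}\Big\|\sum_{j=a}^bc_je(k_jx+jt)\Big\|_\infty .
\]
The partial sums will be controlled by a partition of unity whose pieces are sent to separate parts of the spectrum. This device goes back to Men$'$shov; we use it in the form found in \cite[\S1]{O} and \cite[Lemma 2.1]{KO} (see also \cite{KP}), but in an auxiliary variable.

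\begin{lemma}\label{key}
Let $f\colon\T\to[-1,1]$ be measurable, $0<\eps<1$, and $\delta>0$. There is a real-valued graph polynomial $H$ on $\T^2$ with $c_0=0$ such that
\[
\|H\|_*\le C/\eps,\qquad|\{(x,t)\colon|H(x,t)-f(x)|>\delta\}|<\eps .
\]
\end{lemma}

\begin{proof}
First, suppose that $f=\sigma$ takes only the values $\pm1$. Let $D$ be the triangular function on $\T$ with base $[-\eps/8,\eps/8]$ and integral $1$. Its Fourier coefficients are nonnegative, and their sum is $D(0)=8/\eps$. Take a partial sum
\[
Q(z)=\sum_{0<|\nu|\le m}a_\nu e(\nu z)
\]
of the Fourier series of $1-D$ that is uniformly within $\delta/8$ of $1-D$. The numbers $a_\nu=a_{-\nu}$ are real, $|a_\nu|\le1$, and $\sum|a_\nu|\le8/\eps$. With $\Psi_\nu$ from Lemma \ref{torus} and $\Psi_{-\nu}=\overline{\Psi_\nu}$, put
\[
H_0(x,v,z)=\sum_{0<|\nu|\le m}a_\nu\Psi_\nu(x,v)e(\nu z).
\]
This function is real and bounded by $8/\eps$. It can be made as close as we wish in $L^1$ to $\sigma(x)Q(z+\theta(x,v))$. For fixed $(x,v)$, the latter is within $\delta/8$ of $\sigma(x)$ for all $z$ outside an arc of length $\eps/4$. So we may assume that
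\begin{equation}\label{H0}
|\{|H_0-\sigma|>\delta/4\}|<\eps/2 .
\end{equation}

Choose an integer $L\ge2$ that exceeds, for every $\nu$, the sum of the moduli of the coefficients of $\Psi_\nu$. For $i=1,\dots,L$, let $\Delta_i$ be the triangular function of height $1$ with base $[(i-1)/L,(i+1)/L]$. Let $\alpha_i$ be the Fej\'er means of the $\Delta_i$, of a common degree so large that $(1+8/\eps)\sum_i|\alpha_i-\Delta_i|\le\delta/4$. Then
\begin{equation}\label{alpha}
\alpha_i\ge0,\qquad\sum_i\alpha_i=1,\qquad\sum_\mu|\widehat{\alpha_i}(\mu)|\le1,\qquad|\widehat{\alpha_i}(\mu)|\le1/L .
\end{equation}
Define
\[
H_1(x,v,w,z)=\sum_{i=1}^L\alpha_i(w)H_0\big(x,v,(m+1)^iz\big)=\sum_{i,\nu}a_\nu\alpha_i(w)\Psi_\nu(x,v)\,e\big(\nu(m+1)^iz\big).
\]
We call the terms of the last sum blocks. The numbers $\nu(m+1)^i$ are distinct and nonzero, so $H_1$ is a real graph polynomial. We have $H_1-\sigma=\sum_i\alpha_i(w)(H_0(x,v,(m+1)^iz)-\sigma)$, and replacing $\alpha_i$ by $\Delta_i$ changes this sum by at most $\delta/4$. For each $w$, at most two of the $\Delta_i(w)$ are nonzero. Hence, by \eqref{H0}, $|H_1-\sigma|\le\delta/2$ off a set of measure less than $\eps$.

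Let $H(x,t)$ be obtained from $H_1$ by the substitution $(v,w,z)=(t,Rt,\dots,R^{d+1}t)$ with $R$ large. By Lemma \ref{subst}, $|H-\sigma|\le\delta$ off a set of measure less than $\eps$. The monomials of $H_1$ receive distinct nonzero frequencies $j$ in $t$. They are ordered first by their frequency in $z$, then by their frequency in $w$, and then by their frequency in $v$. Thus a sum over $j\le b$ consists of several complete blocks and at most one incomplete block. By \eqref{alpha}, the complete blocks contribute at most $\sum_i\alpha_i\sum_\nu|a_\nu|\le8/\eps$. The modulus of the incomplete block has the form
\[
|a_\nu|\,\Big|\Psi_\nu\sum_{\mu<\mu_0}\widehat{\alpha_i}(\mu)e(\mu w)+\widehat{\alpha_i}(\mu_0)e(\mu_0w)\Psi'\Big|,
\]
where $\Psi'$ is a sum of some of the monomials of $\Psi_\nu$. This is at most $2$, by \eqref{alpha} and the choice of $L$. Therefore $\|H\|_*\le20/\eps$.

In the general case, write $f=\sum_{r\ge1}2^{-r}\sigma_r$ with measurable $\sigma_r=\pm1$, and choose $r_0$ with $2^{-r_0}\le\delta/2$. Let $H^{(r)}$ be the polynomial just constructed for $\sigma_r$, with the parameters $\eps/(2r^2)$ and $\delta/2$. Put
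\[
H(x,t)=\sum_{r=1}^{r_0}2^{-r}H^{(r)}(x,R^rt),
\]
where $R$ exceeds the degrees in $t$ of all the $H^{(r)}$. Different summands have disjoint sets of frequencies in $t$, so $H$ is a graph polynomial with $c_0=0$. We have $\|H\|_*\le\sum_r2^{-r}\cdot40r^2/\eps\le C/\eps$, and $|H-f|\le\delta$ off a set of measure less than $\sum_r\eps/(2r^2)<\eps$.
\end{proof}

\subsection{Inductive construction}
Put $a=1$ if $\Lambda$ is strongly ample, and $a=3$ if it is merely ample.

\begin{lemma}\label{step}
For every measurable $f\colon\T\to[-1,1]$ and every $\eps\in(0,1)$, there is a real trigonometric polynomial $P$ with spectrum in $\Lambda$ such that $\|P\|_U\le C\eps^{-a}$ and $|\{|f-P|>1/2\}|<\eps$.
\end{lemma}

\begin{proof}
Let $H=\sum_{|j|\le n}c_je(k_jx+jt)$ be any polynomial given by Lemma \ref{key}. We put $k_j=0$ when $c_j=0$. Since $H$ is real, $k_{-j}=-k_j$. For large $N$, the frequencies $jN+k_j$ of $H(x,Nx)$ increase with $j$, so
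\begin{equation}\label{norms}
\|H(x,Nx)\|_U\le\|H\|_* .
\end{equation}
If $\Lambda$ is strongly ample, we apply Lemma \ref{key} with $\delta=1/4$ and take $P(x)=H(x,Nx)$, where $N$ is large and satisfies \eqref{ample} with $T=0$. The claim follows from \eqref{norms} and Lemma \ref{subst}.

Now let $\Lambda$ be ample. Applying the definition to the sequence $k_{-n},\dots,k_n$, we find arbitrarily large $N$, and $T\ge N$, such that $\pm(T+jN+k_j)\in\Lambda$ for $|j|\le n$. The polynomial $H(x,Nx)\cos2\pi Tx$ then has spectrum in $\Lambda$, and its norm in $U$ is at most $\|H\|_*$. Together with Lemmas \ref{key} and \ref{subst}, this proves the following statement.

\begin{itemize}
\item[($*$)] For every real measurable $h$ with $|h|\le1$, every $\eta\in(0,1)$, and every $\delta>0$, there are arbitrarily large $T$ and real polynomials $P$ with spectrum in $\Lambda$ such that $\|P\|_U\le C/\eta$ and $|P-h\cos2\pi Tx|\le\delta$ off a set of measure less than $\eta$.
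\end{itemize}

We get rid of the cosine by means of a Riesz product, as in \cite[\S3.4]{KO}. Let $R$ be the least integer with $(0.91)^R\le\eps/4$, and let $\eta=\eps/(4R)$. We construct integers $T_1,\dots,T_R$ and polynomials $P_1,\dots,P_R$ one after another. Put
\[
\Pi_0=1,\qquad\Pi_s=\Pi_{s-1}\,(1-\cos2\pi T_sx).
\]
Suppose that $\int\Pi_{s-1}=1$, so that $|\{\Pi_{s-1}>1/\eta\}|\le\eta$. Apply ($*$) to $h=\eta f\Pi_{s-1}\chi_{\{\Pi_{s-1}\le1/\eta\}}$ with $\delta=\eta/(4R)$, and divide by $\eta$. We obtain $T_s$ and a real polynomial $P_s$ with spectrum in $\Lambda$ such that $\|P_s\|_U\le C\eta^{-2}$ and
\[
|P_s-f\,\Pi_{s-1}\cos2\pi T_sx|\le\frac1{4R}
\]
off a set of measure less than $2\eta$. We take $T_s$ so large that $\int\Pi_s=1$ and $\int\Pi_s^{1/2}\le0.91\int\Pi_{s-1}^{1/2}$. This is possible by Lemma \ref{subst}, because $\int_0^1(1-\cos2\pi t)^{1/2}dt=2\sqrt2/\pi<0.91$.

Let $P=\sum_sP_s$. Since $\sum_s\Pi_{s-1}\cos2\pi T_sx=1-\Pi_R$, we have $|f-P|\le\Pi_R+1/4$ off a set of measure less than $2R\eta=\eps/2$. Moreover, $|\{\Pi_R>1/4\}|\le2\int\Pi_R^{1/2}\le\eps/2$. Finally, $\|P\|_U\le CR^3\eps^{-2}\le C\eps^{-3}$.
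\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Treating the real and imaginary parts separately, we may assume that $f$ is real and $|f|\le1$. Put $f_0=f$ and $\eps_s=\eps/(2(s+1)^2)$. Suppose that $|f_s|\le2^{-s}$. Lemma \ref{step}, applied to $2^sf_s$, gives a real polynomial $P_s$ with spectrum in $\Lambda$ such that $\|P_s\|_U\le C2^{-s}\eps_s^{-a}$ and the set $E_s=\{|f_s-P_s|>2^{-s-1}\}$ has measure less than $\eps_s$. Put $f_{s+1}=(f_s-P_s)\chi_{\T\setminus E_s}$, and continue.

The series $g=\sum_{s\ge0}P_s$ converges in $U$, its spectrum lies in $\Lambda$, and $\|g\|_U\le C\eps^{-a}$. The set $\bigcup_sE_s$ has measure less than $\eps$. Outside it, $f-\sum_{r\le s}P_r=f_{s+1}\to0$, that is, $g=f$.
\end{proof}

\subsection{The real line}
Let $\omega(x)=(1+|x|)^{-14}$. A function as in Theorem \ref{line} becomes bounded and compactly supported after a change on a set of small measure. So the theorem follows from the next lemma.

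\begin{lemma}\label{weighted}
Let $\Lambda$ be ample, let $f$ be measurable on $\R$ with $|f|\le\omega$, and let $0<\eps<1$. There is $g\in U(\R)$ with spectrum in $\Lambda+[-1,1]$ such that $|\{f\ne g\}|<\eps$ and $\|g\|_u+\|g\|_1\le C\eps^{-6}$.
\end{lemma}

\begin{proof}
It suffices to find such a $g$ with $|\{|f-g|>\omega/2\}|<\eps$ in place of $|\{f\ne g\}|<\eps$. The iteration in the proof of Theorem \ref{main}, with the bound $|f_s|\le2^{-s}\omega$, then gives the claim.

We decompose $f$ by means of a tight Gabor frame, as in \cite{DGM}. Fix a real even Schwartz function $\psi$ such that $\widehat\psi$ is supported in $[-1,1]$ and $\sum_{k\in\Z}\widehat\psi(\xi+k)^2=1/2$. Put $\psi_n(x)=\psi(x-n/2)$ for $n\in\Z$. For $l\in\Z$, the Fourier transform of $\psi(x)\psi(x+l)$ vanishes outside $(-2,2)$. So the Poisson formula gives
\[
\sum_n\psi_n(x)\psi_n(x+l)=2\int_\R\widehat\psi(\xi)^2e(l\xi)\,d\xi=\begin{cases}1,&l=0,\\0,&l\ne0.\end{cases}
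\]
Hence $f=\sum_n\psi_nh_n$, where the functions $h_n(x)=\sum_{l\in\Z}f(x+l)\psi_n(x+l)$ are $1$-periodic. The ratio $\omega(x)/\omega(n)$ and its reciprocal are at most $C(1+|x-n/2|)^{14}$. In particular, $|h_n|\le C\omega(n)$.

Let $0<\eta<1$ and $\eta_n=\eta(1+|n|)^{-2}$. Apply Theorem \ref{main} to $h_n$, with an exceptional set of measure less than $\eta_n^2$. We obtain $g_n\in U$ with spectrum in $\Lambda$ such that
\[
\|g_n\|_U\le C\omega(n)\eta_n^{-6}=C\eta^{-6}(1+|n|)^{-2},\qquad\int_\T|h_n-g_n|^{1/6}\le C\omega(n)^{1/6}\eta_n .
\]
Put $g=\sum_n\psi_ng_n$.

If $P$ is a trigonometric polynomial, then $S_R(\psi_nP)$ differs from $\psi_n\sum_{|k|\le R-1}\widehat P(k)e(kx)$ by at most four terms, each bounded by $\|\widehat\psi\|_1\|P\|_U$. So multiplication by $\psi_n$ maps $U$ into $U(\R)$ with norm at most $C$. Therefore $g\in U(\R)$, its spectrum lies in $\Lambda+[-1,1]$, and $\|g\|_u+\|g\|_1\le C\eta^{-6}$. By the rapid decay of $\psi$,
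\[
\int_\R\Big(\frac{|f-g|}\omega\Big)^{1/6}\le\sum_n\int_\R\Big(\frac{|\psi_n|}\omega\Big)^{1/6}|h_n-g_n|^{1/6}\le C\sum_n\eta_n\le C\eta .
\]
Thus $|\{|f-g|>\omega/2\}|\le C\eta$, and it remains to take $\eta$ equal to a small multiple of $\eps$.
\end{proof}

\subsection{Sharp inequalities}
Theorem \ref{sharp} needs one deep result, which rests on Carleson's theorem. It is due to Kislyakov \cite{K95}; see also the last subsection of \cite{KP}.

\begin{trm}
Let $f$ be an integrable function on $\T$ or $\R$ with $|f|\le1$, and let $\eps>0$. There is a measurable function $\varphi$ with $0\le\varphi\le1$ such that $|\{\varphi\ne1\}|\le\eps$ and $\|\varphi f\|_u\le C\log(2+\eps^{-1}\|f\|_1)$.
\end{trm}

\begin{proof}[Proof of Theorem \ref{sharp}]
On the line, we first replace $f$ by zero on a set of measure less than $\eps/4$ to make its support compact. On the circle, we put $\omega=1$. Let $h=\varphi f$ be given by the theorem just quoted, with $\eps/4$ in place of $\eps$.

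Let $p=h*\Phi$, where $\Phi$ is a Fej\'er kernel on $\T$, or a dilate $R\Phi_0(Rx)$ of a fixed nonnegative Schwartz function on $\R$ with integral $1$ and compact spectrum. Then $p$ has compact spectrum $K$, $\|p\|_\infty\le1$, and $\|p\|_u\le\|h\|_u$. As $\Phi$ concentrates at zero, $\int|h-p|/\omega\to0$. So, for any $\delta>0$, we can arrange that $|h-p|\le\delta\omega$ outside a set $E$ with $|E|<\eps/4$.

Apply Theorem \ref{main} or Lemma \ref{weighted} to the function equal to $h-p$ outside $E$ and to zero on $E$. We obtain a function $g_1$ in $U$ or $U(\R)$, with spectrum in $\widetilde\Lambda$, that equals $h-p$ off a set of measure less than $\eps/2$. It satisfies $\|g_1\|_\infty\le\|g_1\|_u\le C\delta\eps^{-6}$, which is at most $\eps$ if $\delta$ is small. The function $g=p+g_1$ has all the required properties.
\end{proof}

\end{document}
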